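\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title{Inverse scattering on asymptotically conic manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of an asymptotically conic manifold from its scattering matrix at all energies, when the metric is unknown near infinity. Waves on two manifolds are matched through their restrictions to the characteristic surface at infinity. We prove that, in every dimension $n\ge2$ and for every cross-section of the cone, the scattering matrix and the Taylor series of the metric at infinity determine the manifold up to isometry. The scattering matrix alone suffices for non-resonant cross-sections. These include all but countably many dilations of any closed Riemannian manifold. Nothing is assumed about topology, conjugate points or trapping.
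\end{abstract}

\section{Introduction.}

Let $\overline M$ be a compact connected smooth manifold of dimension $n\ge2$, with interior $M$ and boundary $Y$. Consider the equation
\begin{equation}\label{1.1}
(H-\lambda^2)u=0,\qquad H=-\Delta_g,\quad\lambda>0,
\end{equation}
where $g$ is a scattering metric in the sense of Melrose [M]. We take it in the normal form
\begin{equation}\label{1.2}
g=dr^2+r^2h(1/r)\quad\text{on }(r_0,\infty)\times Y .
\end{equation}
Here $1/r$ is a boundary defining function, and $h(\e)$ is a family of metrics on $Y$, smooth up to $\e=0$. Thus $g$ approaches the cone over the \emph{cross-section} $(Y,h(0))$.

We use the following facts from [M] and [HV]. For each $f\in C^\infty(Y)$ there is a unique solution of \eqref{1.1} which has the form
\begin{equation}\label{1.3}
P(\lambda)f=r^{-\frac{n-1}2}\big(e^{-i\lambda r}a_-+e^{i\lambda r}a_+\big),
\qquad a_\pm\in C^\infty(\overline M),\quad a_-|_Y=f,
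\end{equation}
near $Y$. The Taylor series of $a_\pm$ at $Y$ is determined by $a_\pm|_Y$ and the Taylor series of $h$. The \emph{scattering matrix} $S(\lambda)f=a_+|_Y$ is unitary in $L^2(Y)$, and $r^{-1}P(\lambda)$ is bounded from $L^2(Y)$ to $L^2$. The operator
\begin{equation}\label{1.4}
\mathcal Pf=(2\pi)^{-1/2}\int_0^\infty P(\lambda)f(\lambda,\cdot)\,d\lambda
\end{equation}
is unitary from $L^2(\R_+\times Y)$ onto $L^2(M)$, and $H\mathcal P=\mathcal P\lambda^2$.

An isometry which is the identity near infinity does not change $S(\lambda)$. The inverse problem is to decide whether this is the only ambiguity.

We call the cross-section \emph{resonant} if there is a smooth symmetric 2-tensor $a\ne0$ on $Y$ such that $a(\dot c(s),\dot c(s))$ is $2\pi$-periodic with mean zero along every unit speed geodesic $c$. The Fourier coefficients of this function then give an eigenfunction of the geodesic flow whose frequency is a nonzero integer. Since $L^2$ of the unit sphere bundle is separable, for any closed $(Y,h_0)$ there are at most countably many $\alpha>0$ such that $(Y,\alpha^2h_0)$ is resonant. A cross-section with mixing geodesic flow, for instance a negatively curved one, is never resonant.

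Let $(M_j,g_j)$, $j=1,2$, be two manifolds as above with the same cross-section. We mark the corresponding objects by the index $j$.

\begin{theorem}\label{t1}
Suppose that the cross-section is not resonant and that $S_1(\lambda)=S_2(\lambda)$ for all $\lambda>0$. Then there is an isometry of $(M_1,g_1)$ onto $(M_2,g_2)$ which is the identity for large $r$.
\end{theorem}

The main work is in the next theorem, which holds for every cross-section.

\begin{theorem}\label{t2}
Suppose that $h_1$ and $h_2$ have the same Taylor series at $\e=0$ and that $S_1(\lambda)=S_2(\lambda)$ for all $\lambda>0$. Then the conclusion of Theorem \ref{t1} holds.
\end{theorem}

In particular, a rapidly decreasing perturbation of any given scattering metric is determined by the scattering matrix. For resonant cross-sections, such as the unit sphere, we do not decide in general whether $S(\lambda)$ determines the Taylor series of $h$.

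When the metric is known near infinity, the problem is solved by the boundary control method (see [B], [BK], [KKL]). Very general results of this kind are in [IL], where the observed ends are assumed to be isometric. S\'a Barreto [S1] recovered asymptotically hyperbolic manifolds with an unknown end, using a support theorem for radiation fields. The conic problem is stated in [S2], where such a support theorem is proved for warped product ends. Joshi and S\'a Barreto [JS] recovered the Taylor series of a short range perturbation when $n\ge3$ and $Y$ is the unit sphere, a sphere of irrational radius or a real projective space. For related results on geodesic data see [GLT]. These results on the Taylor series leave a rapidly decreasing difference of the metrics undetermined, and Theorem \ref{t2} removes it. Theorem \ref{t1} also allows an unknown term of order $1/r$ in $h$.

Our starting point is the approach of Eskin [E] to the boundary inverse problem. He restricts the solutions to a characteristic surface, uses the energy identity on that surface to transfer solutions of one equation to solutions of the other, and then tests with geometric optics solutions. Here the characteristic surface is null infinity, and the restrictions are the radiation fields of [F]. In [E] the transferred solutions are localized by Tataru's theorem. This requires an open set where the two metrics agree, which we do not have. We use instead a Carleman estimate in the characteristic coordinates, with a weight of the type used in [ASS] and [AS]. It shows that the transfer operator differs from the identity, at a pair of points, by no more than an envelope of $g_2-g_1$ at the \emph{outer} point. Since $r^2$ is convex, geometric optics then improves the envelope, which is impossible unless $g_1=g_2$ near infinity.

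The local step, that $g_1=g_2$ near infinity, is carried out in \S2. Its geometric optics part is proved in \S3. In \S4 we recover the rest of the manifold and the Taylor series.

\section{The local step.}

The purpose of this section and the next is to prove the following lemma.

\begin{lemma}\label{l2.1}
Under the assumptions of Theorem \ref{t2}, $g_1=g_2$ for large $r$.
\end{lemma}

Identify both ends with $E=(r_0,\infty)\times Y$, and identify functions on $M_j$ with half-densities by means of the volume of $g_j$. Then $L^2(E)$ is a common subspace of $L^2(M_1)$ and $L^2(M_2)$. Let $d\theta$ be the volume of $h(0)$. With respect to $|dr\,d\theta|^{1/2}$,
\begin{equation}\label{2.1}
H_j=-\p_r^2+r^{-2}\Lambda_j(1/r),\qquad
\Lambda_j(\e)=-\dv\big(h_j(\e)^{-1}d\big)+q_j(\e).
\end{equation}
Here $q_j$ is real and smooth up to $\e=0$, and $q_2-q_1$ vanishes at $\e=0$ at least to the same order as $h_2-h_1$. Put $\Box_j=\p_t^2+H_j$, $B=H_2-H_1$, and
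\begin{equation}\label{2.2}
U=\mathcal P_2\mathcal P_1^{-1},\qquad\text{so that}\quad H_2U=UH_1 .
\end{equation}
The operator $U$ is unitary. The radiation fields of the wave $e^{-it\sqrt H}\mathcal Pf$ are the Fourier transforms in $\lambda$ of $f$ and $S(\lambda)f$. Thus a wave $u$ on $M_1$ and the wave $Uu$ on $M_2$ have the same restrictions to past and future null infinity. This is the analogue of [E, Lemma 2.4].

\begin{lemma}\label{l2.2}
There are $\rho,r_1,\tau_0,C>0$ with the following property. Let $\chi(r)$ be smooth, equal to $0$ for $r\le r_1$ and to $1$ for $r\ge2r_1$. For $\varphi\in\operatorname{Dom}H_1$ and $R>0$ put
\[
u=\cos(t\sqrt{H_1})\varphi,\qquad v=\chi(Uu-u),\qquad
F=R^{-2}\big((r+\rho)^2-t^2\big)_+ .
\]
Then for $\tau\ge\tau_0$, in the norm of $L^2(\R\times E)$,
\begin{equation}\label{2.3}
\|F^\tau(1+F)^{-1}v\|\le CR^2\|F^\tau(1+F)\Box_2v\|,
\end{equation}
where
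\begin{equation}\label{2.4}
\Box_2v=-\chi Bu+[H_2,\chi](Uu-u).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{2.4} follows from \eqref{2.2}. By the assumptions and \eqref{1.3}, the function $P_2(\lambda)f-P_1(\lambda)f$ decreases rapidly on $E$ with all its derivatives. Its Schwartz seminorms are countably many finite measurable functions of $\lambda$. So almost all of $\R_+$ is covered by compact sets on which each of them is bounded. Let $\varphi$ be a finite sum of functions $\mathcal P_1(c(\lambda)f)$, with $c$ bounded and supported in such a set. Then $v$ decreases rapidly in $r$ with all derivatives, uniformly in $t$. These $\varphi$ are dense in $\operatorname{Dom}H_1$. The right side of \eqref{2.3} is continuous in the graph norm, because $B$ has rapidly decreasing coefficients and $|t|\le r+\rho$ on $\supp F$. By Fatou's lemma it is enough to consider these $\varphi$.

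Let $\sigma=r+\rho$ and $A(r)=r^{-2}\Lambda_2(1/r)$. The leading coefficient of $2A+\sigma A'$ is
$-2\rho r^{-3}h_2^{-1}-\sigma r^{-4}\p_\e h_2^{-1}$.
It is negative definite if $\rho$ is large and $r\ge r_1\ge\rho$. The potential term is $O(r^{-3})$. Hence
\begin{equation}\label{2.5}
2A+\sigma A'\le C\sigma^{-3}\quad\text{as forms on }L^2(Y).
\end{equation}
In the region $\sigma>|t|$ write the characteristic coordinates as $\sigma\pm t=e^{\xi\pm\eta}$. Then $e^{2\xi}\Box_2=\p_\eta^2-\p_\xi^2+Q$, where $Q=e^{2\xi}A$, and $\p_\xi Q\le C/\sigma$ by \eqref{2.5}. For $\psi=e^{2p\xi}v$ we have
\[
e^{(2p+2)\xi}\Box_2v=(\p_\eta^2-\p_\xi^2-4p^2+Q)\psi+4p\,\p_\xi\psi .
\]
We square this in $L^2(d\xi\,d\eta\,d\theta)$ and integrate by parts. There are no boundary terms, since $\psi$ and its derivatives are $O(e^{2p\xi}r^{-\infty})$. We get
\[
\|e^{(2p+2)\xi}\Box_2v\|^2\ge16p^2\|\p_\xi\psi\|^2-Cp\|\sigma^{-1/2}\psi\|^2 .
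\]
For fixed $\eta$ the difference $\xi-\log\sigma$ is constant, so Hardy's inequality gives $\|\psi/\log\sigma\|\le2\|\p_\xi\psi\|$. The last term is therefore absorbed for large $p$, and
\[
\|\p_\xi(F^pv)\|\le CR^2\|F^{p+1}\Box_2v\| .
\]
We apply this with $p$ and with $p+1$, and use the identity
\[
2F^{p+1}v=\p_\xi(F^{p+1}v)-F\p_\xi(F^pv).
\]
Since $dt\,dr=R^2F\,d\xi\,d\eta$, we obtain \eqref{2.3} with $\tau=p+\frac12$.
\end{proof}

From now until \S4 we put $s=\log r$. Derivatives $\p^\alpha$, distances and integrals refer to the cylinder $\R_s\times Y$, and half-densities are trivialized by $|ds\,d\theta|^{1/2}$. We have $g_j=r^2\hat g_j$, where $\hat g_j=ds^2+h_j$, and
\begin{equation}\label{2.6}
B=-\dv(r^{-2}b'\,d)+r^{-2}b'',\qquad b'=\hat g_2^{-1}-\hat g_1^{-1}.
\end{equation}
The pair $b=(b',b'')$ is $O(r^{-\infty})$ with all derivatives, and $b'(ds,\cdot)=0$.

By \emph{rescaling at a point} $z$ we mean dividing $g_j$ by $r(z)^2$ and dividing $r,t$ by $r(z)$. This multiplies $H_j$ and $B$ by $r(z)^2$. It does not change $U$, $\hat g_j$, $b$ or the form of \eqref{2.6}.

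Suppose that Lemma \ref{l2.1} is false. For large $N$ define
\begin{equation}\label{2.7}
m=\sup_{r\ge r_1}r^N\sum_{|\alpha|\le n+5}|\p^\alpha b|,\qquad
\delta=mr^{-N}=e^{-N(s-s_*)} .
\end{equation}
Since $\supp b$ is unbounded, $m^{1/N}=e^{s_*}\to\infty$ as $N\to\infty$. In what follows $N$ is sufficiently large, and constants depend neither on $N$ nor on the points considered.

Interpolating on half-cylinders between $|b|\le\delta$ and the uniform bounds for the derivatives of $b$, we get
\begin{equation}\label{2.8}
|\p^\alpha b|\le C_{\alpha,\vartheta}\min(1,\delta^{1-\vartheta}),\qquad0<\vartheta<1 .
\end{equation}
Taylor's formula at $s=s_*+N^{-1/2}$ then shows that
\begin{equation}\label{2.9}
\p^\alpha b=O(N^{-\infty})\quad\text{for }s\ge s_*-N^{-1/4}.
\end{equation}

Let $W(x,y)$ be the Schwartz kernel of $U-I$ on $E\times E$. Denote by $r_+$ and $r_-$ the larger and the smaller of $r(x)$, $r(y)$.

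\begin{lemma}\label{l2.3}
There are constants $r_2\ge2r_1$, $C_0\ge2$, $d\ge1$ and $C$ such that, with
\[
\omega(x,y)=r_+^{-N}\min\big(1,(C_0r_-/r_+)^{N/2}\big),
\]
every $\Psi\in C_0^\infty(\{r_->r_2\})$ satisfies
\[
|\langle W,\Psi\rangle|\le CN^Cm\sum_{|\alpha|\le d}\iint\omega\,|\p^\alpha\Psi|\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Let $r(x_0)\ge r(y_0)=R\ge r_2$, where $r_2$ is large. Let $\varphi$ be supported within distance $1/N$ of $y_0$, with $\|\varphi\|_{C^4}\le1$. We use Lemma \ref{l2.2} with $R+\rho$ in place of $R$, and rescale at $y_0$. Then
\[
F=(1+\varrho)^{-2}\big((r+\varrho)^2-t^2\big)_+,\qquad
|b|+|\p b|\le\delta_0r^{-N},
\]
where $\varrho=\rho/R\le\frac1{10}$ and $\delta_0=mR^{-N}$. Put $a=2/(1+\varrho)\ge1.8$. By the finite speed of propagation, $|t|\ge|r-1|-C/N$ on $\supp u$. Hence on this set
\[
F\le\big(1+a(r-1)+C|r-1|/N\big)_+ .
\]
So there $F=0$ for $r\le\frac13$, and by Bernoulli's inequality
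\begin{equation}\label{2.10}
F\le\min\big((1+C/N)r^a,\ 3r\big).
\end{equation}

Take $\tau=N/a+2$. By \eqref{2.10}, $F^\tau(1+F)r^{-N}\le Cr^{-5}$ on $\supp u$. Elliptic regularity bounds $r^{-2}\p^\alpha u(t)$, $|\alpha|\le2$, in $L^2(r\ge\frac13)$ uniformly in $t$. Thus the first term of \eqref{2.4} contributes at most $C\delta_0$ to \eqref{2.3}. The second term has $L^2$ norm $O(R^2)$ for each $t$, and $F\le(C/R)^2$ on its support. It contributes at most $C^NR^{-N}\le\delta_0$.

On the other hand, $\big((r+\varrho)/(1+\varrho)\big)^{1+\varrho}\ge r$. So $F^\tau(1+F)^{-1}\ge cr^N$ for $|t|\le1/N$ and $r\ge\frac12$. The same argument applied to $H_1\varphi$ estimates $\p_t^2v$, and we may restrict to $t=0$. Therefore the $L^2$ norm of $W\varphi$ on the ball of radius $1/N$ about $x_0$ is at most $CN^C\delta_0r(x_0)^{-N}$. The choice $\tau=3N/4$ gives in the same way the bound $C^N\delta_0r(x_0)^{-3N/2}$. In the original scale these two bounds give $CN^Cm\,\omega(x_0,y_0)$.

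If $r(x_0)\le r(y_0)$, we interchange the two manifolds, which replaces $W$ by its adjoint. Finally, we cut $\Psi$ into pieces supported in products of such balls, on which $\omega$ varies by a bounded factor, and expand each piece in a Fourier series.
\end{proof}

Changes of coordinates cannot be detected by geometric optics, so we separate them from $b$. We use a weighted solenoidal gauge, as in [SUV]. Extend $\hat g_1=ds^2+h_1$ to the whole cylinder, with $h_1$ constant for $s\ll0$. For a real vector field $Z$ let $A_Z=Z+\frac12\dv Z$. On $E$ the commutator $[A_Z,H_1]$ has the form \eqref{2.6}, with coefficients
\[
\mathcal D'Z=\mathcal L_Z\hat g_1^{-1}-2Z^s\hat g_1^{-1}\qquad\text{and}\qquad\mathcal D''Z .
\]
Here $\mathcal D''$ is a third order operator, which we extend to the cylinder so that its coefficients are bounded with all derivatives. Put
\[
\beta=\chi b/\delta,\qquad D'=\delta^{-1}\mathcal D'\delta,\qquad D''=\delta^{-1}\mathcal D''\delta .
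\]
By \eqref{2.7} and \eqref{2.8}, $|\p^\alpha\beta|\le CN^{|\alpha|}$ for $|\alpha|\le n+5$, and $|\p^\alpha\beta|\le C_\alpha N^{|\alpha|}\delta^{-\vartheta}$ for all $\alpha$.

With $N$ as a parameter, the principal symbol of $D'$ is a constant multiple of the symmetric product with $\zeta+iN\,ds$. This symbol is injective. Freezing the coefficients, we find that
\[
\|D'V\|^2\ge c\,(\|\nabla V\|^2+N^2\|V\|^2)
\]
for large $N$. So the equation $D'^*D'V=D'^*\beta'$ has a unique solution $V\in H^1$. It belongs to all Sobolev spaces, since $\beta$ does. Define
\begin{equation}\label{2.11}
\gamma=(\gamma',\gamma'')=(\beta'-D'V,\ \beta''-D''V),\qquad\text{so that}\quad D'^*\gamma'=0 .
\end{equation}
Fix a small $\vartheta>0$. The operator $D'^*D'$ remains coercive after conjugation by $e^{-|s-s_0|}$ or by $\delta^\vartheta e^{-|s-s_0|}$, uniformly in $s_0$, since the logarithmic derivatives of these weights are at most $2\vartheta N$. Combining this with interior elliptic estimates on balls of radius $1/N$, we obtain
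\begin{equation}\label{2.12}
\|V\|_{C^3}+\sup|\gamma|\le CN^C,\qquad
|\p^\alpha\gamma|\le C_\alpha N^{|\alpha|+C}\delta^{-\vartheta}.
\end{equation}

Let $L=H_{2,x}-H_{1,y}$. Approximate solutions of $L\Psi=0$ give information on $\gamma$ through their jets on the diagonal.

\begin{lemma}\label{l2.4}
Let $\Psi\in C_0^\infty(\{r_->r_2\})$. Rescale at any point, and form $\omega$ with the rescaled $r$. Suppose that, for $|\alpha|\le d$, we have $\omega|\p^\alpha L\Psi|\le\e$ everywhere and $\omega|\p^\alpha B_x\Psi|\le\e$ on the diagonal. Then
\[
I(\Psi)=\int r^{-N-2}\big(\gamma'\cdot d_xd_y\Psi+\gamma''\Psi\big)(x,x)\,dx
\]
satisfies $|I(\Psi)|\le CN^C\e\,(1+\operatorname{diam}\supp\Psi)^2$.
\end{lemma}

\begin{proof}
Write $\operatorname{tr}\Psi=\int\Psi(x,x)\,dx$. Integration by parts gives $\operatorname{tr}H_{1,x}\Psi=\operatorname{tr}H_{1,y}\Psi$. By \eqref{2.2} the kernel of $U$ is annihilated by $L$. Hence
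\[
\operatorname{tr}B_x\Psi=\operatorname{tr}L\Psi=-\langle W,L\Psi\rangle .
\]
For $A=A_{\delta V}$ we also have $\operatorname{tr}[A,H_1]_x\Psi=\operatorname{tr}A_x(L-B_x)\Psi$. The operator $B-[A,H_1]$ has the form \eqref{2.6} with coefficients $\delta\gamma=\delta_0r^{-N}\gamma$, where $\delta_0$ is the value of $\delta$ at the point of rescaling. One more integration by parts gives
\[
\delta_0I(\Psi)=-\langle W,L\Psi\rangle-\operatorname{tr}A_x(L-B_x)\Psi .
\]
It remains to use Lemma \ref{l2.3} and \eqref{2.12}.
\end{proof}

In \S3 we shall deduce the following from Lemma \ref{l2.4}.

\begin{lemma}\label{l2.5}
For every $\alpha$ we have $\sup|\p^\alpha\gamma|=O(N^{-\infty})$.
\end{lemma}

Assume this for the moment. Since $\beta'(ds,\cdot)=0$, \eqref{2.11} gives $(D'V)(ds,\cdot)=O(N^{-\infty})$. In terms of the radial and tangential parts of $V$, this reads
\[
(\p_s-N+1)V^s=O(N^{-\infty}),\qquad
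(\p_s-N)V^{\rm tan}+h_1^{-1}d_\theta V^s=O(N^{-\infty}),
\]
with all derivatives. We integrate these equations from $s=+\infty$. It follows that $V$, and hence $\beta$, is $O(N^{-\infty})$ with all derivatives. Therefore
\[
\sum_{|\alpha|\le n+5}|\p^\alpha b|\le\delta/2
\]
for $r\ge2r_1$. This also holds for $r_1\le r\le2r_1$, where $\delta\to\infty$. It contradicts the definition \eqref{2.7} of $m$. So Lemma \ref{l2.1} follows from Lemma \ref{l2.5}.

\section{The end of the proof of Lemma \ref{l2.1}.}

It remains to prove Lemma \ref{l2.5}. For a point $z$ of the cylinder let $w$ be normal coordinates at $z$ for the metric $r(z)^{-2}r^2\hat g_1$. Let $\chi_0(w)$ be a fixed cutoff with small support, equal to $1$ near $0$. Put
\[
\widehat\gamma_z(\zeta)=\int\chi_0(w)\,e^{i\zeta\cdot w-N|w|^2}\gamma(w)\,dw .
\]
We estimate $\widehat\gamma_z$ separately for moderate and for high frequencies. The first estimate uses formal complex phases, as in H\"ormander's constructions [H].

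\begin{lemma}\label{l3.1}
We have $\widehat\gamma_z(\zeta)=O(N^{-\infty})$, uniformly in $z$ and in $|\zeta|\le N^{40}$.
\end{lemma}

\begin{proof}
By \eqref{2.12} only the region $|w|\le N^{-2/5}$ matters, and the assertion holds if $s(z)\le s_*-N^{-1/3}$. For the remaining $z$ we rescale at $z$. By \eqref{2.9} the coefficients of $B$ are $O(N^{-\infty})$ within distance $CN^{-2/5}$ of $z$. So we may replace $L$ there by $L_1=H_{1,x}-H_{1,y}$. Put
\[
\mu=(|\zeta|^2+N^2)^{1/2},\qquad G=e^{i\zeta\cdot w-N|w|^2},
\]
\[
\Theta_0(w)=\mu^{-1}\big(\zeta\cdot w-iN\log r(w)+iN|w|^2\big).
\]
Then $e^{i\mu\Theta_0}=r^NG$. The vector $\kappa=\nabla\Theta_0(0)$ satisfies $\kappa\cdot\bar\kappa=1$, and we may assume that $|\kappa_1|\ge n^{-1/2}$.

Near the diagonal we use the midpoint coordinates $x=\exp_wv$, $y=\exp_w(-v)$ of $g_1$. Since $\operatorname{Hess}r^2\ge g_1$ near infinity,
\begin{equation}\label{3.1}
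r_+^2\ge\tfrac12\big(r(x)^2+r(y)^2\big)\ge r(w)^2+\tfrac12|v|_{g_1}^2 .
\end{equation}
At $v=0$ the principal symbol of $L_1$ is $g_1^{-1}(\xi_w,\xi_v)$. Hence the eikonal equation of $L_1$, with data $\Theta=\Theta_0(w)$ on $v_1=0$, is non-characteristic. It can be solved in formal power series at $w=v=0$.

The differential of the midpoint with respect to either endpoint is one half of the parallel transport, up to $O(|v|^2)$. So $\Theta_0(w)$ itself solves the eikonal equation up to $O(|v|^2)$, and therefore $\Theta-\Theta_0=O(|v|^3)$. The Taylor coefficients of $\Theta$ depend smoothly on $(\zeta,N)/\mu$, which ranges over a compact set, and they are real when $N/\mu=0$. We truncate $\Theta-\Theta_0$ at a high order. Then $\mu\operatorname{Im}(\Theta-\Theta_0)=O(N|v|^3)$, and \eqref{3.1} gives
\begin{equation}\label{3.2}
\omega\,|e^{i\mu\Theta}|\le e^{-cN(|w|^2+|v|^2)}
\end{equation}
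near the origin.

We solve the transport equations in the same way. For the amplitude $a$ we prescribe
\[
a|_{v_1=0}=a''(w)+\mu^2a'(w;v_2,\dots,v_n),
\]
where $a'$ is a quadratic form in $v_2,\dots,v_n$. Let $\Psi$ be $e^{i\mu\Theta}a$, truncated at a high order and cut off where $|w|+|v|\sim N^{-2/5}$. Recall that $N\le\mu\le2N^{40}$. By \eqref{3.2} and Lemma \ref{l2.4}, $I(\Psi)=O(N^{-K})$, where $K$ is as large as we please if the orders of truncation are high enough.

On the diagonal the symmetric part of $d_xd_y$ equals $\frac14(\p_w^2-\p_v^2)$ plus first order terms. Thus, apart from the cutoff and the factor $r^{-2}$, the integral $I(\Psi)$ pairs $(\gamma',\gamma'')$ with
\begin{equation}\label{3.3}
G\cdot\Big(\mu^2\big(-\tfrac12\tilde a'-\tfrac14a''\,d\Theta_0\otimes d\Theta_0+O(\mu^{-1})\big),\ a''\Big).
\end{equation}
Here $\tilde a'$ is the extension of $a'$ to all $v$ which is constant in the direction $\nabla\Theta_0(w)$. By \eqref{2.11} we may add to the first component of \eqref{3.3} the tensor $D'(\mu Ge)$, for any vector field $e(w)$. At $w=0$ its leading term is a nonzero multiple of $\mu^2(\bar\kappa\otimes e+e\otimes\bar\kappa)$.

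At $w=0$ the forms $\tilde a'$ are exactly the symmetric matrices which annihilate $\kappa$. Since $\kappa\cdot\bar\kappa=1$, the matrices $\bar\kappa\otimes e+e\otimes\bar\kappa$ form a complement to them. So, after removing the factors $G$ and $\mu^2$, the map from $(a',a'',e)$ to the test pair is a uniformly invertible matrix function of $w$, plus a series in positive powers of $\mu^{-1}$ whose coefficients are differential operators. By successive approximations we obtain any prescribed test pair $G\cdot(\mu^2\tau',\tau'')$, with $\tau',\tau''$ smooth, up to an arbitrarily high power of $N^{-1}$. The remainder is estimated by \eqref{2.12}.
\end{proof}

When $|\zeta|$ is very large, the gain in \eqref{3.2} no longer compensates for the loss of derivatives in Lemma \ref{l2.4}. We must then follow two opposite rays for a long time, and on a narrow cone they may meet again. We control the later meetings by a supremum over wave packets (cf.\ [CF]).

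A \emph{packet} at $(z,\zeta)$, $|\zeta|\ge1$, with window $p\in\mathcal S(\R^n)$, is the function
\[
\phi(w)=\hbar^{-n/2}\chi_0(w)\,e^{i\zeta\cdot w}p(w/\sqrt\hbar),\qquad\hbar=2/|\zeta| .
\]
Put
\[
\|p\|_k=\max_{|\alpha|\le k}\sup\,(1+|w|)^k|\p^\alpha p|,\qquad
[\phi]=\hbar^{-2}\Big|\int\gamma'\phi\,dw\Big|+\Big|\int\gamma''\phi\,dw\Big| .
\]
A smooth change of coordinates turns a packet into a packet, since the nonlinear part of the phase can be included in the window. The same is true if $\hbar$ is changed by a factor $\varrho^{\pm1}$, $\varrho\ge1$. In both cases $\|p\|_k$ is bounded by a higher seminorm of the old window, multiplied in the second case by $C\varrho^C$.

\begin{lemma}\label{l3.2}
There is $C_1$ such that for every $K$ there are $k$ and $C$ for which all packets satisfy
\[
[\phi]\le CN^{C_1}\big(1+|\zeta|/N^{20}\big)^{-K}\|p\|_k .
\]
\end{lemma}

\begin{proof}
Let $\nu(\zeta)=(1+|\zeta|/N^{20})^K$, and let $\mathcal A$ be the supremum of $\nu(\zeta)[\phi]$ over all packets with $\|p\|_k\le1$. It is finite if $k$ is large compared with $K$, because for fixed $N$ all derivatives of $\gamma$ are bounded. By \eqref{2.12} the packets with $|\zeta|\le N^{20}$ contribute at most $CN^{C_1}$. So it suffices to prove that
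\begin{equation}\label{3.4}
[\phi]\le C\hbar^K+CN^{-3}\mathcal A/\nu(\zeta)\quad\text{for }|\zeta|\ge N^{20},\ \|p\|_k\le1 .
\end{equation}
Note that now $\hbar\le2N^{-20}$.

\emph{Reduction to Gaussians.} The inversion formula for the windowed Fourier transform gives
\[
p(w)=\iint c(w_0,\zeta_0)\,e^{i\zeta_0\cdot w-|w-w_0|^2}dw_0\,d\zeta_0,\qquad
|c|\le C(1+|w_0|+|\zeta_0|)^{-k}.
\]
For large $k$ the region $|w_0|+|\zeta_0|>\hbar^{-1/10}$ contributes $O(\hbar^K)$ to $[\phi]$. Hence it is enough to prove \eqref{3.4} for
\[
G=\hbar^{-n/2}\chi_0(w)\,e^{2i\kappa\cdot(w-z')/\hbar-|w-z'|^2/\hbar},
\]
where $|z'|\le\hbar^{2/5}$, and $\kappa$ is real with $\big||\kappa|-1\big|\le\hbar^{2/5}$.

Let $J$ be large, depending on $K$. If $\delta(z)>\hbar^J$, then $|\p^\alpha\gamma|\le C_\alpha N^{|\alpha|+C}\hbar^{-J}$ for $|w|\le1/N$, by \eqref{2.12}. Integration by parts then gives $[G]=O(\hbar^\infty)$. So assume that $\delta(z)\le\hbar^J$. Rescale at $z$ and put $T=C_0\hbar^{-J/N}$. Any fixed power of $T$ is at most $C\hbar^{-1/100}$ when $N$ is large. In the region $r\ge1/T$ the unscaled radius is at least $m^{1/N}/C_0$, which tends to infinity with $N$. Below, $o(1)$ refers to $N\to\infty$.

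\emph{The rays.} Let $e\perp\kappa$, with $e=0$ or $|e|=1/N$. Let $x(t)$ be the $g_2$-geodesic and $y(t)$ the $g_1$-geodesic which start at $z'$ with the covectors
\[
\xi=\kappa+e,\qquad\eta=-\kappa+e .
\]
We follow them on the largest interval $[t_-,t_+]$ on which both stay in $1/T\le r\le T$.

Along either ray, Hamilton's equations for \eqref{1.2} show that the length $\ell$ of the angular momentum is constant up to a factor $1+o(1)$. They also show that $(r^2)''$ is twice the squared speed plus $o(1)\ell^2/r^2$. Hence, as on the exact cone, the projection of the ray to $Y$ has length $\int\ell r^{-2}dt\le\pi+o(1)$, and it follows a geodesic of $h(0)$ up to $o(1)$. The initial radial velocities add up to $O(1/N)$. Therefore, with $c_0=\kappa\cdot\nabla r(z)$,
\begin{equation}\label{3.5}
\begin{aligned}
r(x(t))^2+r(y(t))^2&\ge2-C/N+t^2,\\
r(x(t))^2-r(y(t))^2&=(4c_0+o(1))\,t .
\end{aligned}
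\end{equation}

\emph{The test kernel.} We use the standard propagation of coherent states (see [CR]). In coordinates on the cylinder along the ray, put
\[
u_2(t,x)=e^{i(\varphi(t)+\xi(t)\cdot(x-x(t)))/\hbar}
\sum_{l\le l_0}\hbar^{l/2}p_l\Big(t,\frac{x-x(t)}{\sqrt\hbar}\Big),
\]
where $\varphi$ is the action, and cut this off at distance $\hbar^{2/5}$ from $x(t)$. Taylor expansion of the equation $(i\hbar\p_t-\frac12\hbar^2H_2)u_2=0$ gives a Schr\"odinger equation with a quadratic Hamiltonian for $p_0$, and inhomogeneous equations of the same kind for $p_l$. For Gaussian initial data the $p_l$ are polynomials times a Gaussian, whose covariance is governed by the linearized flow.

While the ray stays in $1/\varrho\le r\le\varrho$, its length in the cylinder is $O(1+\log\varrho)$. By Gronwall's inequality the linearized flow, and hence every seminorm of $p_l$, is bounded by $C\varrho^C$. So for large $l_0$ the equation holds up to $O(\hbar^J)$, with $d$ derivatives. We construct $u_1$ along $y(t)$ for $H_1$ in the same way. In the coordinates $w$ we give both of them the initial window
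\[
p_0(w)=\exp\Big(-\frac12|w|^2-\frac{(e\cdot w)^2}{2(1-|e|^2)}\Big).
\]
Define
\[
\Psi(x,y)=\hbar^{-(n+1)/2}\int_{t_-}^{t_+}u_2(t,x)\,\overline{u_1(t,y)}\,dt .
\]

Up to the errors just mentioned, $L(u_2\bar u_1)=2i\hbar^{-1}\p_t(u_2\bar u_1)$. So $L\Psi$ consists of these errors and of boundary terms at $t_\pm$. By \eqref{3.5}, $\omega\le C$ on $\supp\Psi$. On the supports of the boundary terms, $\omega\le C(C_0/T)^{N/2}=C\hbar^{J/2}$. On the diagonal part of $\supp\Psi$ we have $r\ge1-C/N$, so $\p^\alpha b=O(\hbar^{J/2})$ there by \eqref{2.8}. If $J$ is large, Lemma \ref{l2.4} gives
\begin{equation}\label{3.6}
I(\Psi)=O(\hbar^{K+1}).
\end{equation}
We split $I(\Psi)$ into the parts with $|t|\le t_0$ and $|t|>t_0$, where $t_0$ is a small constant.

\emph{The first meeting.} For $|t|\le t_0$ the supports of $u_1$ and $u_2$ meet only when $t=O(\hbar^{2/5})$. Put $t=\sqrt\hbar\,t'$ and $w=z'+\sqrt\hbar\,w'$. Since $w$ are normal coordinates and $|\xi|=|\eta|$, on the diagonal
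\[
u_2\bar u_1=e^{2i\kappa\cdot(w-z')/\hbar}
\big(p_0(w'-t'\xi)\,p_0(w'-t'\eta)+O(\hbar^{1/4})\big),
\]
where the remainder is measured in the Schwartz space of $(t',w')$. The window $p_0$ was chosen so that, when $|\kappa|=1$,
\[
\int p_0(w'-t'\xi)\,p_0(w'-t'\eta)\,dt'=\sqrt{\pi(1-|e|^2)}\;e^{-|w'|^2}.
\]
Let $\Gamma'=\int\gamma'G\,dw$ and $\Gamma''=\int\gamma''G\,dw$. The factor $r^{-N-2}$ changes the window by $O(N\hbar^{2/5})=O(\hbar^{1/4})$. So this part of $I(\Psi)$ is a positive factor, bounded above and below, times
\begin{equation}\label{3.7}
\hbar^{-2}\big(\Gamma'(e,e)-\Gamma'(\kappa,\kappa)\big)+\Gamma''
+O\big(\hbar^{1/4}\mathcal A/\nu(\zeta)\big).
\end{equation}

\emph{The later meetings.} If $|c_0|\ge\frac12$, the second line of \eqref{3.5} shows that the supports of $u_1$ and $u_2$ are disjoint for $|t|>t_0$. Let $|c_0|<\frac12$. Then both rays stay in $\frac12\le r\le C(1+|t|)$. Up to $o(1)$, their projections run along the same geodesic of $Y$ in opposite directions.

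A geodesic and its reversal never pass through the same point of the unit sphere bundle, for otherwise the velocity would vanish halfway between the two parameter values. By compactness they stay uniformly apart on segments of bounded length. Hence, whenever the supports meet, the angular momenta differ by at least $c$, and the angular velocities by at least $c/r^2$.

Let $\Delta(t)$ be the distance between $x(t)$ and $y(t)$. For each such $t$ the function $\hbar^{-n/2}u_2\bar u_1$ on the diagonal is a packet whose frequency has length between $c/\hbar$ and $C(1+|t|)/\hbar$. Its window has seminorm at most $C(1+|t|)^C(1+\Delta/\sqrt\hbar)^{-2}$. The same holds for $\hbar^{2-n/2}du_2\otimes d\bar u_1$. On the support of these packets $r^2\ge1+t^2/3$, by \eqref{3.5}. So this part of $I(\Psi)$ is at most
\[
\frac{C\mathcal A}{\nu(\zeta)}\int(1+|t|)^C\Big(1+\frac{t^2}3\Big)^{-N/2}
\Big(1+\frac{\Delta(t)}{\sqrt\hbar}\Big)^{-2}\frac{dt}{\sqrt\hbar}
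\le Ce^{-cN}\frac{\mathcal A}{\nu(\zeta)} .
\]
The integral is taken over those $|t|>t_0$ for which the supports meet, and we used the lower bound for the relative velocity to remove the factor $\hbar^{-1/2}$.

\emph{Conclusion.} Put $\mathcal E=\hbar^{K+1}+N^{-5}\mathcal A/\nu(\zeta)$. By \eqref{3.6}, \eqref{3.7} and the last estimate,
\[
\big|\hbar^{-2}\big(\Gamma'(e,e)-\Gamma'(\kappa,\kappa)\big)+\Gamma''\big|\le C\mathcal E
\]
for $e=0$ and for all $e\perp\kappa$ with $|e|=1/N$. Pairing the equation $D'^*\gamma'=0$ with $G$ gives also $\hbar^{-2}|\Gamma'(\kappa,\cdot)|\le C\mathcal E$. Together these inequalities imply $[G]\le CN^2\mathcal E$, which proves \eqref{3.4}.
\end{proof}

For $|\zeta|\ge N^{40}$ the function $\chi_0e^{i\zeta\cdot w-N|w|^2}$ is an integral, over the centre, of packets with bounded seminorms and frequencies comparable to $|\zeta|$. Lemma \ref{l3.2} gives $|\widehat\gamma_z(\zeta)|\le C_KN^{C_1}|\zeta|^{-K/2}$ for every $K$. Together with Lemma \ref{l3.1} this shows that
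\[
\int(1+|\zeta|)^l\,|\widehat\gamma_z(\zeta)|\,d\zeta=O(N^{-\infty})
\]
for every $l$. Fourier inversion at $w=0$ proves Lemma \ref{l2.5}, and with it Lemma \ref{l2.1}. \qed

\section{The global step and the Taylor series.}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{l2.1} the right side of \eqref{2.4} vanishes for large $r$. Letting $\tau\to\infty$ in \eqref{2.3}, we find $r_3$ such that $U\varphi=\varphi$ on $O=\{r>r_3\}$ for every $\varphi$. The same holds for $U^*$. By duality, $U\varphi=\varphi$ on all of $M_2$ if $\varphi\in L^2(O)$.

The rest is a known form of the boundary control method (cf.\ [BD]). In this proof distances are Riemannian. For an open set $\Omega\subset M_j$ let $\Omega_T=\{x:d_j(x,\Omega)<T\}$. By the finite speed of propagation and Tataru's theorem (see [T], [KKL]), the wave $\cos(t\sqrt{H_j})\varphi$ vanishes on $(-T,T)\times\Omega$ if and only if $\varphi=0$ on $\Omega_T$. Equivalently, the spaces $\cos(t\sqrt{H_j})L^2(\Omega)$, $|t|<T$, span a dense subspace of $L^2(\Omega_T)$. By \eqref{2.2},
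\begin{equation}\label{4.1}
UL^2(\Omega)=L^2(\Omega')\quad\text{implies}\quad UL^2(\Omega_T)=L^2(\Omega'_T).
\end{equation}

Apply this to small balls about $z\in O$. It follows that $U$ carries multiplication by $d_1(\cdot,z)$ into multiplication by $d_2(\cdot,z)$.

The functions $d_j(\cdot,z)$, $z\in O$, separate the points of $M_j$. Indeed, suppose that they agree at $x$ and $x'$. Choose $z\ne x$ in $O$, and a nearby point $z'\in O$ on a minimizing geodesic from $z$ to $x$. Then $d_j(z,x')=d_j(z,z')+d_j(z',x')$. So $x'$ lies on the same geodesic at the same distance, and $x'=x$.

By the Stone--Weierstrass theorem, conjugation by $U$ is therefore an isomorphism between the algebras of continuous functions vanishing at infinity on $M_1$ and on $M_2$. It is induced by a homeomorphism $\Phi:M_1\to M_2$, which is the identity on $O$. We have $UL^2(\Omega)=L^2(\Phi\Omega)$ for every open $\Omega$. Applying \eqref{4.1} to shrinking neighborhoods of a point, we see that $\Phi$ preserves distances. By the Myers--Steenrod theorem it is a smooth isometry.
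\end{proof}

To obtain Theorem \ref{t1} we need the weighted ray transform of [JS]. We include a derivation which also covers the terms of order $1/r$.

\begin{lemma}\label{l4.1}
Suppose that $S_1(\lambda)=S_2(\lambda)$ for all $\lambda>0$, and that $h_2^{-1}-h_1^{-1}=\e^ka+O(\e^{k+1})$ with $k\ge1$. Then, for every unit speed geodesic $c$ of $h(0)$,
\begin{equation}\label{4.2}
\int_0^\pi a(\dot c(s),\dot c(s))\sin^ks\,ds=0 .
\end{equation}
Here vectors and covectors are identified by $h(0)$.
\end{lemma}

\begin{proof}
Denote the integral by $\mathcal I$. Fix $\lambda$, let $\hbar\to0$, and put $\varrho=\hbar\lambda r$. By \eqref{2.1} the equation \eqref{1.1} becomes
\[
\big(-\hbar^2\p_\varrho^2+\varrho^{-2}\hbar^2\Lambda_j(\hbar\lambda/\varrho)-1\big)v=0 .
\]
Its semiclassical principal symbol is that of the exact cone. It has the ray $\varrho=1/\sin s$, $\theta=c(s)$, $0<s<\pi$, with Hamiltonian time $dt=\frac12\varrho^2ds$. Near the two ends of the ray, the substitution $v=e^{\pm i\varrho/\hbar}v_\pm$, $y=1/\varrho$, gives
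\[
y^2\big(\pm2i\hbar\p_y-\hbar^2\p_yy^2\p_y+\hbar^2\Lambda_j(\hbar\lambda y)\big)v_\pm=0 .
\]
The operator in parentheses is smooth up to $y=0$, and the ray meets $y=0$ transversally. So the Gaussian beam construction [R] can be carried out along the whole closed ray $0\le s\le\pi$. It gives functions $v_j$, supported near the ray, with $(H_j-\lambda^2)v_j=O(\hbar^\infty r^{-2})$. We give both beams the same incoming value $f$ on $Y$, and denote the outgoing values by $f_j$.

Green's formula for $v_j$ and $P_j(\lambda)f'$, together with the boundedness of $r^{-1}P_j(\lambda)$, shows that
\[
(f_j,S_j(\lambda)f')-(f,f')=O(\hbar^\infty)\|f'\| .
\]
Since $S_1(\lambda)=S_2(\lambda)$ is unitary, $f_2-f_1=O(\hbar^\infty)$ in $L^2(Y)$.

The two beams have the same phase. The operators first differ by a term whose symbol on the ray is $(\hbar\lambda)^k\varrho^{-k-2}a(\dot c,\dot c)$. Hence the amplitudes agree below the order $\hbar^{k-1}$. By the transport equations, their ratio at the outgoing endpoint is
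\[
\exp\big(-\tfrac i2\hbar^{k-1}\lambda^k\mathcal I\big)+O(\hbar^k).
\]
For $k\ge2$ this forces $\mathcal I=0$. For $k=1$ it gives $e^{-i\lambda\mathcal I/2}=1$ for all $\lambda>0$, and again $\mathcal I=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that the Taylor series of $h_1$ and $h_2$ differ. Then \eqref{4.2} holds for some $k\ge1$ and some $a\ne0$. Fix a geodesic and put $A(s)=a(\dot c(s),\dot c(s))$. Applying \eqref{4.2} to its translates, we see that the convolution of $A$ with $\mathbf 1_{[0,\pi]}\sin^k$ vanishes.

The function $\sin^k$ is annihilated by a monic differential operator of order $k+1$ with constant coefficients. This operator maps $\mathbf 1_{[0,\pi]}\sin^k$ to $k!\,(\delta_0-(-1)^k\delta_\pi)$, where $\delta_0$ and $\delta_\pi$ are now Dirac masses. Hence $A(s+\pi)=(-1)^kA(s)$, and $A$ is $2\pi$-periodic. Integrating the convolution over a period, we find that $A$ has mean zero.

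Thus the cross-section is resonant, contrary to the assumption. So the Taylor series agree, and Theorem \ref{t2} applies.
\end{proof}

\end{document}
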